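\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{hypothesis}{Hypothesis $\mathrm{GUE}(\delta)$}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbf E}
\newcommand{\bX}{\mathbf X}
\newcommand{\tX}{\widetilde X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[High points of zeta and the local statistics of its zeros]
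{High points of the Riemann zeta function, multiplicative chaos and the local statistics of the zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M06, 11M50, 60G57, 60G70}
\keywords{Riemann zeta function, high points, multiplicative chaos, GUE hypothesis, moments}

\begin{abstract}
Arguin, Hartung and Kistler conjectured that, on a random unit interval of the critical line, the measure of the $\alpha$-high points of $\log|\zeta|$ and the integral of $|\zeta|^\alpha$ have the same limit once each is divided by its mean. We prove this for all $0<\alpha<2$, assuming the Riemann hypothesis and the GUE hypothesis with a rate of convergence. The limit is the multiplicative chaos of Saksman and Webb. The same assumptions give the Keating--Snaith formula for the $2k$-th moment, arithmetic factor included, for all $0<k<1$. The hypothesis on the zeros makes no reference to the primes. The independence of zeros and primes that is usually postulated in this problem is deduced, in the form needed, from the fact that a subcritical chaos cannot concentrate on a sparse set without clusters.
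\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}

Let $(\theta_p)$, indexed by the primes, be independent and uniform on $[0,2\pi]$, and write $\bE$ for the expectation over them. Let $\tau$ be uniform on $[T,2T]$. As $T\to\infty$, any finitely many of the $p^{-i\tau}$ converge in law to the $e^{i\theta_p}$. This suggests modelling $|\zeta(\frac12+i\tau+ih)|^\alpha dh$, for $h\in[0,1]$, by
\begin{equation}\label{eq:chaos}
\mu_\alpha(dh)=\lim_{P\to\infty}\ \prod_{p\le P}\frac{|1-e^{i\theta_p}p^{-1/2-ih}|^{-\alpha}}{\bE|1-e^{i\theta_p}p^{-1/2}|^{-\alpha}}\,dh .
\end{equation}
The limit exists by martingale convergence. Saksman and Webb \cite{SW16,SW20} showed that for $0<\alpha<2$ it is a Gaussian multiplicative chaos times a positive continuous function. Arguin, Hartung and Kistler \cite{AHK}, following \cite{GKS}, recovered the total mass from the high points of the model, in the version without prime powers. The analogous statements for the circular unitary ensemble (CUE) are proved in \cite{NSW,JLW}.

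For the zeta function itself and an interval $I\subset[0,1]$, put
\begin{align*}
W_{\alpha,T}(I)&=\Leb\big\{h\in I:\ \log|\zeta(\tfrac12+i\tau+ih)|>\tfrac\alpha2\log\log T\big\},\\
Z_{\alpha,T}(I)&=\int_I|\zeta(\tfrac12+i\tau+ih)|^\alpha\,dh .
\end{align*}
We omit $I$ when $I=[0,1]$. Conjecture 1.2 of \cite{AHK}, which is in line with the predictions of Fyodorov and Keating \cite{FK}, says that $W_{\alpha,T}/\E W_{\alpha,T}$ and $Z_{\alpha,T}/\E Z_{\alpha,T}$ have the same limit. Since no coupling of different heights $T$ is specified there, we read this as convergence in probability of the difference to zero. Saksman and Webb proposed $\mu_\alpha$ as the limit of the second quantity.

Orders of magnitude are well understood. See \cite{HRS,HS} for $\E Z_{\alpha,T}$, \cite{AB,AC} for $\E W_{\alpha,T}$, \cite{AOR} for the typical exponent of $Z_{\alpha,T}$, and \cite{ABR} for the maximum. Limit theorems are harder, because the zeros close to $\tau+h$ contribute a factor of order one, and this factor could be correlated with the small primes. The same difficulty appears in the moment problem. Keating and Snaith \cite{KS} conjectured that
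$\E|\zeta(\frac12+i\tau)|^\alpha\sim\fa(\alpha)\fg(\alpha)(\log T)^{\alpha^2/4}$, where
\[
\fa(\alpha)=\prod_p\Big(1-\frac1p\Big)^{\alp\alpha^2/4}\bE\big|1-e^{i\theta_p}p^{-1/2}\big|^{-\alpha},\qquad
\fg(\alpha)=\frac{G(1+\alpha/2)^2}{G(1+\alpha)},
\]
and $G$ is the Barnes function. This is classical for $\alpha=2$ and $\alpha=4$. Gonek, Hughes and Keating \cite{GHK} explained the formula by writing $\zeta$ as a product over primes times a product over zeros. They assumed that the moments of the second product follow random matrix theory and, as a separate \emph{splitting conjecture}, that the two products behave independently. On the Riemann hypothesis (RH), Heap \cite{Heap} proved the splitting up to constants. Rodgers \cite{Rod} deduced from RH and the GUE hypothesis the averages of local ratios of $\zeta$, where the arithmetic factor cancels.

\subsection{Main result}

We show that in the subcritical phase the local statistics of the zeros are enough. Let $\gamma$ run over the ordinates of the non-trivial zeros, with multiplicity. List the numbers $(\gamma-\tau)\frac{\log T}{2\pi}$ as $\dots\le\tilde\gamma_0\le0<\tilde\gamma_1\le\cdots$. List in the same way the points $x_j$ of the sine process, the determinantal process with kernel $\frac{\sin\pi(x-x')}{\pi(x-x')}$. The GUE hypothesis, which goes back to Montgomery \cite{Mon}, asserts that $(\tilde\gamma_j)_{|j|\le H}$ converges in law to $(x_j)_{|j|\le H}$ for each $H$. We ask for a rate in the L\'evy--Prokhorov metric. Let $\mathcal A^\varepsilon$ be the closed $\varepsilon$-neighbourhood of a set $\mathcal A$ in the maximum norm.

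\begin{hypothesis}
There is a constant $A\ge1$ such that for all $T\ge A$, all $H\ge1$ and all Borel sets $\mathcal A\subset\R^{2H+1}$,
\begin{equation}\label{eq:GUE}
\PP\big((\tilde\gamma_j)_{|j|\le H}\in\mathcal A\big)\le\PP\big((x_j)_{|j|\le H}\in\mathcal A^\varepsilon\big)+\varepsilon,
\qquad\varepsilon=\frac{AH^A}{(\log T)^{\delta}} .
\end{equation}
\end{hypothesis}

We expect this for every $\delta<1$. It holds for the CUE of size $\lfloor\log T\rfloor$, by Lemma \ref{lem:dec}(i). The arithmetic corrections to the spacing law of the unfolded zeros are predicted, and observed numerically, to have order $(\log T)^{-2}$; see \cite{BBLM,FM}.

\begin{theorem}\label{thm:main}
Assume RH and $\mathrm{GUE}(\delta)$ for some $0<\delta\le1$, and let $0<\alpha<2\sqrt\delta$. Then for every interval $I\subset[0,1]$,
\begin{equation}\label{eq:main}
\lim_{T\to\infty}\E\left|\frac{W_{\alpha,T}(I)}{\E W_{\alpha,T}}-\frac{Z_{\alpha,T}(I)}{\E Z_{\alpha,T}}\right|=0 .
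\end{equation}
Both random measures $W_{\alpha,T}(\cdot)/\E W_{\alpha,T}$ and $Z_{\alpha,T}(\cdot)/\E Z_{\alpha,T}$ converge in law to $\mu_\alpha$ for the weak topology.
\end{theorem}

The proof also determines the two normalisations.

\begin{theorem}\label{thm:moments}
Under the same assumptions there is $c>0$ such that
\begin{align}
\E|\zeta(\tfrac12+i\tau)|^\alpha&=\fa(\alpha)\fg(\alpha)(\log T)^{\alpha^2/4}\big(1+O((\log T)^{-c})\big),\label{eq:KS}\\
\PP\Big(\log|\zeta(\tfrac12+i\tau)|>\frac\alpha2\log\log T\Big)&\sim\frac{\fa(\alpha)\fg(\alpha)}{\alpha\sqrt{\pi\log\log T}}\,(\log T)^{-\alpha^2/4}.\label{eq:LD}
\end{align}
\end{theorem}

Formula \eqref{eq:LD} is the correction to Selberg's central limit theorem conjectured by Radziwi\l\l{} \cite{Rad}. If $\mathrm{GUE}(\delta)$ holds for every $\delta<1$, both theorems cover the whole range $0<\alpha<2$. The condition $\alpha^2/4<\delta$ has a simple meaning. The $\alpha$-high points have density about $(\log T)^{-\alpha^2/4}$, and they must not fit inside the exceptional set allowed by \eqref{eq:GUE}.

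\begin{remark}
The theorems are conditional. A machine-checked proof of RH was announced in November 2026 \cite{Alp}; we keep RH as an explicit assumption. Hypothesis $\mathrm{GUE}(\delta)$ is open, and it asks for more than the GUE hypothesis without a rate. We use it only for $H$ equal to a small power of $\log T$, and the proof still works if the probability on the right of \eqref{eq:GUE} is multiplied by any fixed power of $\log T$. The method does not reach $\alpha\ge2$.
\end{remark}

\subsection{Outline of the proof}

The aim is Proposition \ref{prop:split}, a pathwise form of the splitting conjecture: after integration over $h$, the function $|\zeta|^z$ may be replaced by a constant times the same power of a short Euler product. We cut $[0,1]$ into blocks, each containing a small power of $\log T$ zeros. By the explicit formula, the accuracy of the replacement on a block depends only on the zeros near that block. Call the block bad if the replacement is inaccurate.

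For the sine process a block is rarely bad (Proposition \ref{prop:second}). This alone is not enough, since the high points are rarer still and might all lie in bad blocks. We therefore prove that bad blocks do not cluster. The probability that $M$ consecutive blocks contain more than a small power of $M$ bad ones is below every power of $\log T$ (Proposition \ref{prop:few}). Hypothesis $\mathrm{GUE}(\delta)$ carries this over to the zeros of $\zeta$, with the error in \eqref{eq:GUE}. Subcritical high points, on the other hand, do cluster. Lemma \ref{lem:sparse} shows that such a thin family of blocks carries a negligible part of $Z_{\alpha,T}$, \emph{however it is correlated with the primes}.

Section \ref{sec:first} treats the primes, Section \ref{sec:second} treats the sine process, and Section \ref{sec:proof} combines them. Several tools are borrowed. Second moments with a barrier are used as in \cite{Ber,AHK,NSW}. Level sets are reached through complex moments as in \cite{JLW}. The random matrix estimates combine integration by parts, in the spirit of \cite{Joh}, with a decoupling of distant singularities, in the spirit of \cite{BF}. Proposition \ref{prop:second} is a quantitative variant of the results of \cite{NSW,JLW}. We prove it in full because we need complex exponents together with a power saving.

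\medskip
\noindent\textbf{Notation.} We write
\[
L=\log T,\quad n=\log L,\quad a=\frac\alpha2\in(0,1),\quad b=\frac{1+a}2,\quad\eta=\frac{1-a}8 .
\]
Unless stated otherwise, $z=\alpha+is$ with $s$ in a fixed bounded interval, and estimates are uniform in $s$. Constants may depend on all fixed parameters, and $c,C>0$ may change from line to line. The symbol $O(L^{-\infty})$ means $O_k(L^{-k})$ for every $k$. Scales such as $r,K,R,\ell,M$ are tacitly rounded to integers. RH is assumed throughout.

\section{First moment estimates}\label{sec:first}

\subsection{Comparison with the model}

Fix a smooth even function $v:\R\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$. We normalise it so that $\log2-\int_{1/2}^1v(\xi)^2\frac{d\xi}\xi$ is Euler's constant. Then, by the prime number theorem in the second case,
\begin{equation}\label{eq:mertens}
\begin{aligned}
\sum_{k\ge1}\frac{v(k/\lambda)^2}k&=\log\lambda+O(1/\lambda),\\
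-\sum_pv\Big(\frac{\log p}\lambda\Big)^2\log\Big(1-\frac1p\Big)&=\log\lambda+O(e^{-c\sqrt\lambda}).
\end{aligned}
\end{equation}
For $1\le r\le L$ put
\[
X(t)=\log|\zeta(\tfrac12+it)|,\qquad X_r(t)=-\sum_pv\Big(\frac{r\log p}L\Big)\log\big|1-p^{-1/2-it}\big| .
\]
Thus $X_r$ is $X$ smoothed over about $r$ mean spacings of the zeros. Let $\bX_r(h)$ be $X_r(\tau+h)$ with $p^{-i\tau}$ replaced by $e^{i\theta_p}$. Square brackets indicate units of the mean spacing: $X_r[y]=X_r(\tau+2\pi y/L)$ for $0\le y\le L/2\pi$, and likewise for $X$ and $\bX_r$. Finally let
\[
u(x)=-\int_0^\infty(1-v(\xi))\cos(2\pi x\xi)\frac{d\xi}\xi .
\]
The function $u(x)-\log|x|$ is smooth, and $u$ and its derivatives decay faster than any power. The next lemma is a form of the hybrid product of \cite{GHK}.

\begin{lemma}\label{lem:explicit}
For $n\le r\le\sqrt L$ and $t\in[T,3T]$ not an ordinate,
\[
X(t)-X_r(t)=\sum_\gamma u\Big(\frac{L(t-\gamma)}{2\pi r}\Big)+O(L^{-\infty}).
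\]
\end{lemma}

\begin{proof}
Let $d=r/L$ and $V(w)=-w^{-1}\int_0^1v'(\xi)e^{-w\xi}d\xi$. This function has a simple pole of residue $1$ at $0$, and $V(w)\ll_k|w|^{-k}\max(1,e^{-\re w})$ for $k\ge1$. Mellin inversion and a shift of the contour give
\[
\sum_{p}\sum_{j\ge1}\frac{\log p}{p^{jw}}\,v(dj\log p)=-\frac{\zeta'}\zeta(w)+\frac1d\sum_\varrho V\Big(\frac{w-\varrho}d\Big)-\frac1dV\Big(\frac{w-1}d\Big),
\]
where $\varrho$ runs over all zeros. Integrate horizontally from $\frac12+it$ to $+\infty$ and take real parts. The pole and the trivial zeros contribute $O(1/T)$. For $\re w\ge0$ and $w\ne0$ we have $\int_w^{w+\infty}V=\int_0^\infty(1-v(\xi))e^{-w\xi}\frac{d\xi}\xi$. This gives the claim with the weight $v(dj\log p)$ on $p^j$ in place of $v(d\log p)$.

The two weights differ only if $j\ge2$ and $p^j>e^{\sqrt L/2}$. The terms with $j\ge3$ contribute $O(e^{-c\sqrt L})$ trivially. So do those with $j=2$, by partial summation and the standard consequence $\sum_{p\le x}p^{-2it}\log p\ll\sqrt x\,L^2$ of RH, valid for $x\le T$.
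\end{proof}

From now on $r_0=\lceil n^5\rceil$.

\begin{lemma}\label{lem:transfer}
There is an event $\cG$ with $\PP(\cG^c)=O(L^{-\infty})$ on which, for all $t\in[\tau,\tau+1]$ and all integers $r\in[r_0,L]$,
\begin{equation}\label{eq:good}
|X_r(t)|\le n^2,\qquad|X_r'(t)|\le n^2L/r,\qquad X(t)\le X_{r_0}(t)+2n/\sqrt{\log n}.
\end{equation}
Write $\E'=\E[\,\cdot\,;\cG]$. Let $\Sigma=\sum_iw_iX_{r_i}[y_i]$ have a bounded number of terms, with $r_0\le r_i\le L$, $\re w_i=O(1)$ and $\im w_i=O(n)$. Then
\begin{equation}\label{eq:transfer}
\E'e^{\Sigma}=\bE\exp\Big(\sum_iw_i\bX_{r_i}[y_i]\Big)+O(L^{-\infty}).
\end{equation}
\end{lemma}

\begin{proof}
Let $D$ be a linear combination of the $p^{\pm ijt}$ with $p^j\le P$, whose coefficients have $\ell^1$-norm at most $P$. Integrating term by term shows that the mixed moments of $D(\tau+h)$ and its conjugate of total order $k$ agree with those of the model up to $O(T^{-1/2})$, provided $P^k\le T^{1/4}$. Suppose that $D=\re\sum d_{p,j}p^{-ijt}$ and $\sum_p(\sum_j|d_{p,j}|)^2\le\sigma^2$, with $\sigma\ge1$. The $2m$-th moment in the model is at most $(Cm\sigma^2)^m$, by Hoeffding's inequality. On a unit interval, $\sup D^{2m}\le\int D^{2m}+2m\int|D|^{2m-1}|D'|$. Hence
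\begin{equation}\label{eq:sup}
\E\sup_{[\tau,\tau+1]}D^{2m}\ll mL\,(Cm\sigma^2)^m\qquad\text{if }P^{2m}\le T^{1/4}.
\end{equation}
Expand the logarithms in $X_r$ and discard the prime powers above $T^{3/r_0}$. This changes $X_r$ and $X_r'$ by $O(L^{-\infty})$. Now apply \eqref{eq:sup} to $X_r$ and $(r/L)X_r'$, with $\sigma^2\ll n$ and $m=\lfloor n^2\rfloor$. A union bound over $r$ gives the first two inequalities in \eqref{eq:good}.

For the third, Soundararajan's inequality \cite[Proposition]{Sou} states on RH that, for $t\asymp T$ and $2\le x\le T$,
\[
X(t)\le\re\sum_{p^j\le x}\frac{1}{j\,p^{j(1/2+1/\log x+it)}}\frac{\log(x/p^j)}{\log x}+\frac L{\log x}+O(1).
\]
Take $\log x=L\sqrt{\log n}/n$. The sum differs from $X_{r_0}(t)$ by $O(\log n)$, coming from $j\ge2$, plus a sum $D$ over primes $p\le x$ with $\sigma^2\ll\log n$. By \eqref{eq:sup} with $m=\lfloor n/(8\sqrt{\log n})\rfloor$, the probability that $\sup|D|>n/\log n$ is $O(e^{-cn\sqrt{\log n}})$.

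Finally let $\Pi$ be the Taylor polynomial of $e^\Sigma$ of degree $k=\lfloor n^4\rfloor$. On $\cG$ we have $\Sigma=O(n^3)$, so $|e^\Sigma-\Pi|\le e^{-k}$. In the model, $\|\Sigma^j\|_2\le(Cn^{3/2}\sqrt j)^j$, so $\|e^\Sigma-\Pi\|_2\le e^{-k}$; also $\|e^\Sigma\|_2\le L^C$. The means of $\Pi$ and $|\Pi|^2$ agree with those of the model up to $O(T^{-1/2})$. By Cauchy--Schwarz, $\E[|\Pi|;\cG^c]=O(L^{-\infty})$. This proves \eqref{eq:transfer}.
\end{proof}

For bounded real $w_i$, independence of the $\theta_p$ and the prime number theorem turn \eqref{eq:transfer} into
\begin{equation}\label{eq:gauss}
\E'\exp\Big(\sum_iw_iX_{r_i}[y_i]\Big)\asymp\exp\Big(\frac14\sum_{i,j}w_iw_j\log\frac L{\max(r_i,r_j,|y_i-y_j|)}\Big).
\end{equation}

\subsection{Changing the cutoff}

We impose smooth barriers with the standard normal distribution function $\Phi$. It satisfies $\Phi(x)\ll e^{\alpha x}$, $1-\Phi(x)\ll e^{-(1-a)x}$ and
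\begin{equation}\label{eq:Phi}
\Phi(x)=\frac1{2\pi i}\int_{1/n-in}^{1/n+in}e^{wx+w^2/2}\,\frac{dw}w+O\big(e^{x/n-n^2/2}\big).
\end{equation}

\begin{lemma}\label{lem:cutoff}
For $r_0\le r\le r'\le L/2$ and every interval $I\subset[0,1]$,
\[
\E'\Big|\int_I\Big(r^{z^2/4}e^{zX_r(\tau+h)}-r'^{\,z^2/4}e^{zX_{r'}(\tau+h)}\Big)dh\Big|\ll L^{a^2}(r'/L)^c .
\]
The same bound holds in the model.
\end{lemma}

\begin{proof}
Put $\lambda=L/r'$. By telescoping we may assume that $r'/r\le2\lambda^\eta$, and by \eqref{eq:gauss} that $\lambda$ is large. Insert the factor $\chi(h)=\Phi(b\log\lambda-X_{2r'}(\tau+h))$ in the integral. By \eqref{eq:gauss} and the bound on $1-\Phi$, this costs $O(L^{a^2}\lambda^{-(1-a)^2/4})$. By \eqref{eq:Phi} and \eqref{eq:transfer}, the second moment of the new integral may be computed in the model.

Write $\bX_r=U+V$ and $\bX_{r'}=U+V'$, where $U$ is the contribution of the primes with $\log p\le\lambda/2$. The integrand is $\chi e^{zU}\Xi$, where
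\[
\Xi=r^{z^2/4}e^{zV}-r'^{\,z^2/4}e^{zV'}
\]
is independent of $(\chi,U)$. Since $\alpha b=a+a^2$, we have
\[
\bE|\chi e^{zU}|^2\ll\lambda^{\alpha b}\,\bE e^{2\alpha U-\alpha\bX_{2r'}}\ll\lambda^{a+2a^2},\qquad
\bE|\Xi|^2\ll r'^{\,2a^2}\lambda^{2\eta}.
\]
The joint Laplace transforms of $V$ and $V'$ at bounded arguments are Gaussian up to a factor $1+O(e^{-c\lambda})$. By \eqref{eq:mertens}, $\operatorname{Var}V-\operatorname{Var}V'=\frac12\log(r'/r)+O(e^{-c\sqrt\lambda})$. Consider the four covariances between one of $V(h),V'(h)$ and one of $V(h'),V'(h')$. Any two of them differ by
\[
\int F(\xi)\cos\big(\lambda(h-h')\xi\big)\frac{d\xi}\xi+O(e^{-c\sqrt\lambda}),
\]
where $F$ is smooth, has compact support in $[\frac12,\infty)$ and satisfies $F^{(k)}(\xi)\ll_k\xi^{-k}$. If $|h-h'|\ge\lambda^{\eta-1}$, this is $O(\lambda^{-2})$. The four terms of $\bE\,\Xi(h)\overline{\Xi(h')}$ then cancel up to $O(r'^{\,2a^2}\lambda^{-2})$. For the other pairs we use Cauchy--Schwarz. Altogether the second moment is
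\[
\ll r'^{\,2a^2}\lambda^{a+2a^2}\big(\lambda^{3\eta-1}+\lambda^{-2}\big)\ll L^{2a^2}\lambda^{-5\eta}.\qedhere
\]
\end{proof}

\subsection{Sparse sets of blocks}

For $r\le r'\le D\le L$, define the overshoot of the barrier at scale $r'$ by
\[
O_{r'}=X_{r'}-X_D-b\log(D/r').
\]
With $Y=X_r-X_D$ and $|y-y'|\le r'$, formula \eqref{eq:gauss} gives
\begin{align}
r^{a^2}\,\E'e^{\alpha Y[y]+(1-a)O_{r'}[y]}&\ll D^{a^2}(D/r')^{-(1-a)^2/4},\label{eq:one}\\
r^{2a^2}\,\E'e^{\alpha Y[y]+\alpha Y[y']-\alpha O_{r'}[y]}&\ll D^{2a^2}\Big(\frac D{r'}\Big)^a\Big(\frac{r'}{\max(r,|y-y'|)}\Big)^{2}.\label{eq:two}
\end{align}
An extra factor $e^{\alpha X_D[y'']}$ in the expectations multiplies both bounds by $(L/D)^{a^2}$.

\begin{lemma}\label{lem:sparse}
Let $M$ and $\ell$ be fixed positive powers of $L$ with $M\ell\le\sqrt L$. Let $S\subset[0,L/2\pi]$ be an interval made of $M$ blocks of length $\ell$. Let $\mathcal B$ be a union of at most $M^{4\eta}$ of these blocks, depending on $\tau$ in an arbitrary measurable way. Then for $r_0\le r\le\ell$,
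\[
r^{a^2}\,\E'\frac1{|S|}\int_{\mathcal B}e^{\alpha X_r[y]}\,dy\ll L^{a^2-c}.
\]
\end{lemma}

\begin{proof}
Take $D=M\ell n^3$ and fix $J$ so large that $D^{1/J}\le M^\eta$. Let $\chi(y)$ be the indicator of the event that $O_{r'}[y]\le0$ for all scales $r'=D^{1-j/J}\ge r$ with $j\ge1$. By \eqref{eq:one}, the points with $\chi=0$ contribute $O(L^{a^2-c})$.

Let $w$ be the value of $e^{\alpha X_D}$ at the left end of $S$. By \eqref{eq:good}, $e^{\alpha X_D[y]}\asymp w$ on $S$. For a block $B$, let $m_B$ be the mean of $r^{a^2}e^{\alpha Y}\chi$ over $B$. Apply \eqref{eq:two} with the smallest barrier scale $r'\ge\max(r,|y-y'|)$. As $a<1$, we get
\[
\E'[w\,m_B^2]\ll\Big(\frac LD\Big)^{a^2}\frac{D^{2a^2+2/J}}{\ell^2}\iint_{B^2}\Big(\frac D{|y-y'|}\Big)^ady\,dy'
\ll(LD)^{a^2}M^{a+2\eta}n^3 .
\]
Cauchy--Schwarz, over $\tau$ and $B$ together, now yields
\[
\E'\frac wM\sum_{B\subset\mathcal B}m_B\ll\Big(\Big(\frac LD\Big)^{a^2}M^{4\eta-1}\Big)^{1/2}\Big((LD)^{a^2}M^{a+2\eta}n^3\Big)^{1/2}=L^{a^2}M^{-\eta}n^{3/2}.\qedhere
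\]
\end{proof}

\section{Random matrix approximation and second moment estimates}\label{sec:second}

\subsection{Definition of the field and decoupling}

Let $N=\lfloor L\rfloor$. In this section $x_1,\dots,x_N\in\R/N\mathbb Z$ are the rescaled eigenangles of the CUE, unless the sine process is mentioned. They form a determinantal process with kernel $\sin\pi(x-x')/(N\sin\frac{\pi(x-x')}N)$. Their density is proportional to $\exp\sum_{i\ne j}g(x_i-x_j)$, where
\[
g(x)=\log\Big|2\sin\frac{\pi x}N\Big|=-\sum_{k\ge1}\frac1k\cos\frac{2\pi kx}N .
\]
Define $g_r$ by inserting $v(rk/N)$ in this series, and put
\[
\tX(y)=\sum_jg(y-x_j),\qquad\tX_r(y)=\sum_jg_r(y-x_j).
\]
By Poisson summation,
\begin{equation}\label{eq:poisson}
\tX(y)-\tX_r(y)=\sum_xu\Big(\frac{y-x}r\Big),
\end{equation}
where $x$ runs over the periodic extension of the configuration to $\R$. This is the same function of the points as in Lemma \ref{lem:explicit}.

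For linear statistics $\sum f(x_j)$ and $\sum\tilde f(x_j)$ of mean zero, let $\cC$ be the bilinear form $\sum_k|k|f_k\tilde f_{-k}$ in the Fourier coefficients. Then
\begin{equation}\label{eq:cov}
\cC\big(\tX_r(y),\tX_{r'}(y')\big)=\frac12\log\frac N{\max(r,r',|y-y'|)}+O(1).
\end{equation}
We use three classical facts. First, $\E e^{\cT}\le e^{\cC(\cT,\cT)/2}$ for a smooth real linear statistic $\cT$ of mean zero; this is the monotonicity in the strong Szeg\H o theorem \cite[Chapter 6]{Sim}. Second, by \cite{KS}, for bounded $z$ with $\re z\ge0$,
\begin{equation}\label{eq:CUEmoment}
\E e^{z\tX(y)}=\prod_{j=1}^N\frac{\Gamma(j)\Gamma(j+z)}{\Gamma(j+z/2)^2}=\fg(z)N^{z^2/4}\big(1+O(1/N)\big).
\end{equation}
By these two facts and H\"older's inequality, all exponential moments below are at most $N^C$. Third, the number of points in an arc is a sum of independent Bernoulli variables \cite{HKPV}, with variance $O(\log N)$. Put $\nu=\sum_j\delta_{x_j}-dx$. Bernstein's inequality gives, with probability $1-O(L^{-\infty})$,
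\begin{equation}\label{eq:rigid}
|\nu(B)|\le n^2\quad\text{for every arc }B .
\end{equation}

For any finite rank kernel $\cK$ on a bounded subset of $\R$, let $P_\cK$ be the complex measure on finite configurations, of total mass one, whose correlation functions are $\det\cK(x_i,x_j)$. We write $\|\cdot\|$ for total variation and $\|\cdot\|_{\rm tr}$ for the trace norm. For two Hermitian contractions, bounds of the following kind are known for free fermions \cite{BMEL}. We need arbitrary perturbations.

\begin{lemma}\label{lem:trace}
If $\cK$ and $\mathcal E$ have finite rank and $0\le\cK\le1$, then $\|P_{\cK+\mathcal E}-P_\cK\|\le e^{4\|\mathcal E\|_{\rm tr}}-1$.
\end{lemma}

\begin{proof}
Let $V\subset L^2$ be a finite-dimensional space containing the ranges of $\cK$, $\mathcal E$ and $\mathcal E^*$. Let $\mathsf a^*(f)$ and $\mathsf a(f)$ be the creation and annihilation operators on the exterior algebra $\bigwedge V$; they have norm $\|f\|_2$. For an operator $Q$ on $V$, define a linear functional $\omega_Q$ on the degree-preserving operators of $\bigwedge V$ by
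\[
\omega_Q\big(\mathsf a^*(f_1)\cdots\mathsf a^*(f_k)\,\mathsf a(f_k')\cdots\mathsf a(f_1')\big)=\det\langle f_i',Qf_j\rangle .
\]
For a bounded function $F$ of the configuration, let $\widehat F$ be the compression to $\bigwedge V$ of multiplication by $F$ on $\bigwedge L^2$. If $0\le Q\le1$, then $\omega_Q$ is a state and $\int F\,dP_Q=\omega_Q(\widehat F)$. Indeed, this is the representation of a determinantal process as a mixture of squared Slater determinants \cite{HKPV}. Both sides are polynomials in $Q$, so the identity holds for all $Q$.

The anticommutation relations and the cofactor expansion of a rank one perturbation give
\[
\omega_{Q+f\langle f',\cdot\rangle}(B)=\omega_Q(B+\mathcal DB),\qquad
\mathcal DB=\mathsf a(f')[B,\mathsf a^*(f)]+[B,\mathsf a^*(f)]\,\mathsf a(f').
\]
The map $\mathcal D$ has norm at most $4\|f\|_2\|f'\|_2$. Applying this to each term of the singular value decomposition of $\mathcal E$ gives $\omega_{\cK+\mathcal E}=\omega_\cK\circ\prod_i(1+\mathcal D_i)$ with $\sum_i\|\mathcal D_i\|\le4\|\mathcal E\|_{\rm tr}$. The lemma follows.
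\end{proof}

\begin{lemma}\label{lem:dec}
\textup{(i)} On an interval of length $l\le N/100$, the laws of the CUE and of the sine process differ by $O(l/N)$ in total variation.

\textup{(ii)} Let $I_1,\dots,I_k\subset[-N/8,N/8]$ be intervals of length $l$ at mutual distances $d_{ij}\ge10l$. The joint law of the configurations in $I_1$ and $I_2$ is within $O(l/d_{12})$ of the product law. Moreover, let $F_1,\dots,F_m$ take values in $[0,1]$, each depending on the configuration in one of the intervals, with every interval used. Then their joint cumulant is
\[
\ll_m\sum_{\Gamma}\prod_{\{i,j\}\in\Gamma}\frac l{d_{ij}},
\]
where $\Gamma$ runs over the trees on $\{1,\dots,k\}$. The same holds for the sine process.
\end{lemma}

\begin{proof}
Let $I,I'$ be intervals of length $l$. Let $f$ be holomorphic on the disc of radius $3l$ around the difference of their centres. Expanding $f$ in a power series shows that the kernel $f(x-x')\sin\pi(x-x')$ on $I\times I'$ has trace norm $O(l\sup|f|)$.

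In (i), the CUE kernels of sizes $N$ and $N'\ge N$ therefore differ by $O(l/N)$ in trace norm. Apply Lemma \ref{lem:trace} and let $N'\to\infty$.

In (ii), the part of the kernel on $I_i\times I_j$ has trace norm $O(l/d_{ij})$ for $i\ne j$. Lemma \ref{lem:trace} gives the first claim. Next multiply the parts on $I_i\times I_j$ and $I_j\times I_i$ by a complex variable $s_{ij}=s_{ji}$. The cumulant becomes a polynomial in these variables. By Lemma \ref{lem:trace} it is $O_m(1)$ on the polydisc $|s_{ij}|\le d_{ij}/l$. It vanishes whenever the graph $\{s_{ij}\ne0\}$ is disconnected, because the measure is then a product.

Group the monomials according to the set $\Gamma$ of variables that they contain. Only connected graphs $\Gamma$ occur. Each group is $O_m(1)$ on the polydisc, by inclusion--exclusion, and is divisible by $\prod_\Gamma s_{ij}$. By the Schwarz lemma, its value at $s_{ij}\equiv1$ is $O_m(\prod_\Gamma l/d_{ij})$. Now pass to a spanning tree of $\Gamma$. The case of the sine process follows by letting $N\to\infty$.
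\end{proof}

\subsection{Integration by parts}

Let $K\le N^{1/100}$ be a fixed positive power of $N$, and put $\Lambda=\tX-\tX_K$. For $y=(y_1,y_2)$ consider
\[
\cL=z_1\Lambda(y_1)+z_2\Lambda(y_2),\qquad\cT=\sum_{i=1,2}\sum_jw_{ij}\tX_{r_j}(y_i).
\]
Each $z_i$ is bounded, and is either zero or has positive real part. The second sum has a bounded number of terms, with $K\le r_j\le N$, $\re w_{ij}=O(1)$ and $\im w_{ij}=O(n)$. Set
\[
q(t)=t\,\cC(\cL,\cT)+\tfrac12t^2\,\cC(\cT,\cT).
\]
A subscript $*$ means that all $z_i$ and $w_{ij}$ are replaced by their real parts.

\begin{lemma}\label{lem:loop}
Let $Q$ be a square of side $K$, let $3Q$ be its concentric triple, and put $\mathcal M=\sup_Qe^{q_*(1)}\cdot\sup_{3Q}\E e^{\cL_*}$. Let $\omega$ be smooth and supported in $Q$, with $|\omega|+K|\nabla\omega|\ll1$. Then
\begin{gather}
\int_Q\E e^{\cL_*+\cT_*}\,dy\ll K^2\mathcal M,\label{eq:loopupper}\\
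\int\omega\,\big(\E e^{\cL+\cT}-e^{q(1)}\E e^{\cL}\big)\,dy\ll K^{3/2}\mathcal M .\label{eq:loop}
\end{gather}
\end{lemma}

\begin{proof}
Write $\cT=\sum_jf(x_j)$. Let $\psi$ be the trigonometric polynomial of mean zero with $2g*\psi'=f$, so that $\psi'$ has Fourier coefficients $-|k|f_k/N$. For $f=g_r$, the function $2\psi'+1/N$ is the periodisation of $r^{-1}\hat v(x/r)$. Therefore
\begin{equation}\label{eq:psi}
\|\psi^{(k)}\|_\infty+\|\psi^{(k+1)}\|_1\ll_knK^{-k}\qquad(k\ge0).
\end{equation}
We move the eigenangles and the two marked points along the same vector field,
\[
\mathcal V=\sum_j\psi(x_j)\partial_{x_j}+\sum_{i=1,2}\psi(y_i)\partial_{y_i}.
\]
Put $B(x,x')=(\psi(x)-\psi(x'))g'(x-x')$, with $B(x,x)=\psi'(x)$. Define $B_r$ in the same way from $g_r$, with $B_r(x,x)=0$. The divergence of $\mathcal V$ in the variables $x_j$, plus the derivative along $\mathcal V$ of the logarithm of the density, is $\sum_{i,j}B(x_i,x_j)$. Since $\int B(x,x')dx'=-f(x)/2$, we find
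\begin{align*}
\sum_{i,j}B(x_i,x_j)&=-\cT+\iint B\,d\nu\,d\nu,\\
\mathcal V\tX_r(y_i)=\sum_jB_r(y_i,x_j)&=\cC(\tX_r(y_i),\cT)+\int B_r(y_i,\cdot)\,d\nu .
\end{align*}
The second line also holds for $\tX$ and $B$.

We claim that $\partial_x\partial_{x'}B$, $\partial_xB(y_i,x)$ and, for $r\ge K$, $\partial_xB_r(y_i,x)$ have $L^1$-norm $O(n/K)$. Where the two arguments of $B$ are at distance at least $K$, this follows from \eqref{eq:psi}, from $g^{(k)}(d)\ll|d|^{-k}$, and from $\|\psi(\cdot+d)-\psi\|_1\le|d|\,\|\psi'\|_1$. Where their difference $d$ is smaller, write $B=dg'(d)\int_0^1\psi'(x'+\xi d)\,d\xi$ and use \eqref{eq:psi}; the $k$-th derivative of $dg'(d)$ is $O(N^{-k})$. For $B_r$ use $\|g_r'\|_\infty+\|g_r''\|_1\ll1/r$. This proves the claim. On the event \eqref{eq:rigid}, all the integrals against $\nu$ are thus $O(n^5/K)$. They are always $O(N^C)$.

Let $\Psi_t=e^{-q(t)}\E e^{\cL+t\cT}$ for $0\le t\le1$, so that $\partial_t\Psi_t=e^{-q(t)}\E[(\cT-q'(t))e^{\cL+t\cT}]$. Let $\varpi(y)$ be a Lipschitz weight. Integrate by parts along $\mathcal V$ against $\varpi e^{-q(t)+\cL+t\cT}$ times the density. This is allowed because $|x|^{z_i}$ is absolutely continuous. The total derivatives of $\psi(y_i)$ and of $q(t)$ with respect to $y$ are $O(n^2/K)$. We obtain
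\begin{equation}\label{eq:ode}
\Big|\frac d{dt}\int\varpi\Psi_t\,dy\Big|\ll n^C\int\Big(\frac{|\varpi|}K+|\nabla\varpi|\Big)\,|e^{-q(t)}|\,\E e^{\cL_*+t\cT_*}\,dy .
\end{equation}
Here the complement of \eqref{eq:rigid} contributes $O(L^{-\infty})$ to each expectation, by Cauchy--Schwarz. This is absorbed because $\E e^{\cL_*+t\cT_*}\ge1$ by Jensen's inequality.

Take first real parameters and $\varpi=\exp(-\operatorname{dist}(y,Q)/\sqrt K)$. Gronwall's lemma gives
\begin{equation}\label{eq:gronwall}
\int_Qe^{-q_*(t)}\,\E e^{\cL_*+t\cT_*}\,dy\ll K^2\sup_{3Q}\E e^{\cL_*},
\end{equation}
which contains \eqref{eq:loopupper}.

In general $\re q=q_*-q_\circ$, where $q_\circ$ is formed from $\im\cL$ and $\im\cT$. These two statistics share only the frequencies $N/2K\le|k|\le N/K$. Cauchy--Schwarz in this band gives $\cC(\im\cL,\im\cT)\ll\cC(\im\cT,\im\cT)^{1/2}$. Hence $q_\circ(t)\le q_\circ(1)+O(1)$, that is,
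\[
|e^{q(1)-q(t)}|\ll e^{q_*(1)-q_*(t)} .
\]
Now take $\varpi=\omega e^{q(1)}$ in \eqref{eq:ode} and use \eqref{eq:gronwall}. The left side of \eqref{eq:loop} is $O(n^CK\mathcal M)$.
\end{proof}

We record the consequences for one point. Let
\[
m(z)=\E e^{z\Lambda(0)},\qquad\beta=\cC(\Lambda(0),\tX_K(0))=O(1),\qquad c_z=m(z)e^{z^2\beta}.
\]
Apply \eqref{eq:loop} with $z_1=z$, $z_2=0$ and $\cT=z\tX_K(y_1)$. By rotation invariance the average over $y$ has no effect. Compare with \eqref{eq:CUEmoment}, using \eqref{eq:mertens}. For each fixed real $x>0$ this gives $m(x)\asymp K^{x^2/4}$. For $z=\alpha+is$ it then gives
\begin{equation}\label{eq:cz}
c_z\ll K^{a^2},\qquad c_z=\fg(z)K^{z^2/4}+O\big(K^{a^2-1/2}N^{s^2/4}\big).
\end{equation}
For two points, with $\re z_i\le\alpha$, we have
\begin{equation}\label{eq:factor}
\E e^{\cL}=m(z_1)m(z_2)+O(1/K)\qquad\text{if }K^{20}\le|y_1-y_2|\le N/10 .
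\end{equation}
Indeed, by \eqref{eq:poisson}, the points farther than $K^2$ from $y_i$ contribute $O(L^{-\infty})$ to $\Lambda(y_i)$. The remaining points are within $O(K^{-18})$ of being independent, by Lemma \ref{lem:dec}(ii). By Cauchy--Schwarz the error is $O(K^{-9}m(4\alpha)^{1/2})=O(1/K)$. At any distance, $\E e^{\cL_*}\le m(2\alpha)\ll K^{2a^2+2}$.

\subsection{Second moment computation}

From now on
\[
R=L^\kappa,\qquad K=R^{(1-a)/50},
\]
where $0<\kappa<1/4$ is a constant that will be chosen in Section \ref{sec:proof}.

\begin{proposition}\label{prop:second}
There is $c_0\in(0,\frac12)$, depending only on $\alpha$, such that for $R^{1-c_0}\le\ell\le R$,
\[
\E\Big|\frac1\ell\int_0^\ell\big(e^{z\Lambda(y)}-c_z\big)\,e^{z(\tX_K-\tX_R)(y)}\,dy\Big|\ll R^{a^2-2c_0}.
\]
\end{proposition}

\begin{proof}
Fix $J$ so large that $R^{4/J}\le K^\eta$, and let $c_0\le1/J$. Put $Y=\tX_K-\tX_R$, $O_{r}=\tX_r-\tX_R-b\log(R/r)$ and
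\[
\chi(y)=\prod_r\Phi\big(-O_r(y)\big),
\]
where $r$ runs over the scales $R^{1-j/J}\ge2K$ with $j\ge1$. In view of \eqref{eq:cov} and \eqref{eq:loopupper}, the computations \eqref{eq:one} and \eqref{eq:two} apply here, with $K$ as the finest scale and $D=R$. For \eqref{eq:two} this is meant on average over squares of side $K$.

By \eqref{eq:one}, inserting $\chi$ in the integral costs $O(R^{a^2-(1-a)^2/(4J)})$. Smoothing the ends of $[0,\ell]$ on the scale $K$ costs $O(R^{a^2}K/\ell)$. We write the second moment of what remains as an integral over $(y_1,y_2)$, and split it by a smooth partition of unity into squares of side $K$. Let $d=|y_1-y_2|$ and $d_0=RK^{-1/8}$.

\emph{Squares that meet $\{d\le d_0\}$.} Take absolute values, and use $\chi(y_1)\ll e^{-\alpha O_r(y_1)}$ at the smallest barrier scale $r$ that exceeds $d$ on the square. By \eqref{eq:two} and \eqref{eq:factor}, the mean of the integrand over the square is
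\[
\ll R^{2a^2+2/J}\big(R/\max(d,K)\big)^a ,
\]
with an extra factor $K^2$ if $d\le2K^{20}$. These squares contribute
\[
\ll\frac{R^{2a^2+2/J+a}}\ell\big(d_0^{1-a}+K^{22}\big)\ll R^{2a^2+3/J}K^{-\eta}\le R^{2a^2-1/J}.
\]

\emph{The other squares.} Expand $\chi(y_1)\chi(y_2)$ by \eqref{eq:Phi}. Up to $O(L^{-\infty})$, the integrand becomes a superposition, of total weight $O(n^C)$, of terms
\begin{equation}\label{eq:four}
\E\big[(e^{z\Lambda(y_1)}-c_z)(e^{\bar z\Lambda(y_2)}-\bar c_z)\,e^{\cT}\big].
\end{equation}
Here $\cT$ is $zY(y_1)+\bar zY(y_2)$ plus multiples of the $(\tX_r-\tX_R)(y_i)$, whose coefficients have real part $-1/n$ and imaginary part $O(n)$. For $r\ge2K$ the statistics $\Lambda$ and $\tX_r$ have no common frequency. Also $\cC(\Lambda(y_1),\tX_K(y_2))=O(L^{-\infty})$, since $v(1-v)$ is smooth and $d>d_0$. Hence, up to $O(L^{-\infty})$,
\[
\cC(\Lambda(y_1),\cT)=z\beta,\qquad\cC(\Lambda(y_2),\cT)=\bar z\beta .
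\]
By \eqref{eq:loop} and \eqref{eq:factor}, the four terms in \eqref{eq:four} have the same main term $|c_z|^2e^{\cC(\cT,\cT)/2}$, and it cancels. The mean error over the square is
\[
\ll K^{-1/2}R^{2a^2}(R/d)^{2a^2}\ll R^{2a^2}K^{-1/4}.
\]

The second moment is therefore $O(R^{2a^2-1/J})$, and we may take $c_0=(1-a)^2/(8J)$.
\end{proof}

\subsection{Bad blocks}

We fix the remaining scales:
\[
M=R^{c_0\eta},\qquad\rho=M^{\eta/3},\qquad\ell=R/\rho .
\]
For a configuration of points $x\in\R$ and $r\in\{K,R\}$, put
\[
\Lambda_r(y)=\sum_{|x-y|\le R\rho}u\Big(\frac{y-x}r\Big).
\]
For the CUE and for the rescaled zeros of $\zeta$, the omitted terms sum to $O(L^{-\infty})$. This follows from the decay of $u$, because there are $N$ eigenangles per period and $O(\log(|t|+2))$ ordinates in $[t,t+1]$. Let $\Theta(x)=\exp(z\min(x,2\log R))$. For a block $B$ of length $\ell$ define
\[
\Delta_B=\frac1\ell\int_B\big(\Theta(\Lambda_R)-c_z\,\Theta(\Lambda_R-\Lambda_K)\big)\,dy .
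\]
The truncation in $\Theta$ makes this stable under small displacements. Indeed, $\Theta$ has Lipschitz constant $O(R^4)$, and moving one point by $\varepsilon\le1$ changes $\Lambda_r$ by $O(\sqrt{R\varepsilon})$ in $L^1$. So if at most $2H+1$ points move, each by at most $\varepsilon$, then
\begin{equation}\label{eq:stable}
\Delta_B\text{ changes by }O(R^5H\sqrt\varepsilon).
\end{equation}

\begin{proposition}\label{prop:few}
Cut $[0,M\ell]$ into $M$ blocks of length $\ell$. For the sine process, the probability that more than $M^{4\eta}$ of them satisfy $|\Delta_B|>R^{a^2-c_0}$ is $O(L^{-\infty})$.
\end{proposition}

\begin{proof}
We have
\begin{equation}\label{eq:trunc}
|e^{zx}-\Theta(x)|\le2R^{-4}e^{(\alpha+2)x},\qquad R^{(a+1)^2-4}\le R^{a^2-1}.
\end{equation}
By \eqref{eq:poisson}, \eqref{eq:loopupper} and Proposition \ref{prop:second}, it follows that $\E|\Delta_B|\ll R^{a^2-2c_0}$ for the CUE. Let $F_B$ be the indicator of $|\Delta_B|>R^{a^2-c_0}$. It depends on the points in an interval of length $3R\rho$. By Markov's inequality and Lemma \ref{lem:dec}(i), $\E F_B\ll R^{-c_0}\asymp M^{-1/\eta}$ for the sine process.

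Divide the blocks into $O(\rho^2)$ arithmetic progressions, in each of which these intervals are at distance at least $30R\rho$ from one another. Let $\mathcal N$ be the sum of the $F_B$ over one progression. We bound its $k$-th cumulant in two ways. A joint cumulant of $k$ of the $F_B$ is $O_k(\max\E F_B)$, which gives $O_k(M^{k-1/\eta})$. Summing the tree bound of Lemma \ref{lem:dec}(ii) over the positions gives $O_k(M(\log M)^{k})$. Use the first bound for $k\le1/\eta$ and the second for $k>1/\eta$. In both cases the cumulant is $O_k(M^{2\eta k})$.

Hence $\E\mathcal N^k\ll_kM^{2\eta k}$ for every $k$, and $\PP(\mathcal N>M^{3\eta})=O(L^{-\infty})$. Since $\rho^2M^{3\eta}=o(M^{4\eta})$, the proposition follows.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:moments}}\label{sec:proof}

We return to the zeta function, and assume $\mathrm{GUE}(\delta)$ with $a^2<\delta$.

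\begin{proposition}\label{prop:split}
For $\sqrt L\le r\le L/2$ and every interval $I\subset[0,1]$,
\[
\E'\Big|\int_I|\zeta(\tfrac12+i\tau+ih)|^z\,dh-\fg(z)\,r^{z^2/4}\int_Ie^{zX_r(\tau+h)}\,dh\Big|\ll L^{a^2}(r/L)^c .
\]
\end{proposition}

\begin{proof}
Let $H=R^3$, and fix $\delta'\in(a^2,\delta)$. Choose $\kappa$ so small that the number $\varepsilon$ in \eqref{eq:GUE} satisfies $\varepsilon\le L^{-\delta'}$ and $R^6H\sqrt\varepsilon\to0$. We first prove that for every interval $S\subset[0,L/2\pi]$ of length $M\ell$,
\begin{equation}\label{eq:window}
\E'\Big|\frac1{|S|}\int_S\big(e^{zX[y]}-c_ze^{zX_K[y]}\big)\,dy\Big|\ll L^{a^2-c}.
\end{equation}
Cut $S$ into $M$ blocks, and compute the $\Delta_B$ from the points $\tilde\gamma_j$. Call $B$ bad if $|\Delta_B|>2R^{a^2-c_0}$. Let $\mathcal F$ be the event that more than $M^{4\eta}$ blocks are bad. We claim that
\begin{equation}\label{eq:F}
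\PP(\mathcal F)\ll L^{-\delta'} .
\end{equation}
A shift of $\tau$ by at most $1$ changes probabilities by $O(1/T)$, so we may take $S=[0,M\ell]$. Then only points in $(-R^2,R^2)$ enter the $\Delta_B$. Let $\mathcal A$ be the set of ordered vectors $(x_j)_{|j|\le H}$ that have more than $M^{4\eta}$ bad blocks or satisfy $\min(-x_{-H},x_H)<R^2$. On $\mathcal F$ the vector of zeros lies in $\mathcal A$. Suppose that the vector of the sine process lies in $\mathcal A^\varepsilon$. By \eqref{eq:stable}, either the event of Proposition \ref{prop:few} occurs, or $[-2R^2,2R^2]$ contains at least $H$ points. Both events have probability $O(L^{-\infty})$, the second by Bernstein's inequality. So \eqref{eq:GUE} gives \eqref{eq:F}. This is the only use of $\mathrm{GUE}(\delta)$.

On $\cG$, by \eqref{eq:good} and \eqref{eq:cz}, both terms of the integrand in \eqref{eq:window} are bounded by $L^{o(1)}\mathcal W$, where
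\[
\mathcal W=r_0^{a^2}e^{\alpha X_{r_0}}+K^{a^2}e^{\alpha X_K}.
\]
By \eqref{eq:gauss}, $(\E'\mathcal W^k)^{1/k}\ll L^{ka^2}$ for fixed real $k\ge1$. We split \eqref{eq:window} into three parts.

\emph{The event $\mathcal F$.} Choose $k>1$ with $ka^2<\delta'$. By H\"older's inequality and \eqref{eq:F},
\[
\E'[\mathcal W;\mathcal F]\ll L^{ka^2-\delta'(1-1/k)}=L^{a^2-(1-1/k)(\delta'-ka^2)} .
\]

\emph{The bad blocks, outside $\mathcal F$.} Lemma \ref{lem:sparse}, with $r=r_0$ and with $r=K$, bounds their contribution by $O(L^{a^2-c})$.

\emph{The other blocks.} By Lemma \ref{lem:explicit}, $X=X_R+\Lambda_R$ and $X_K=X_R+\Lambda_R-\Lambda_K$, up to $O(L^{-\infty})$. By \eqref{eq:good}, $X_R$ varies by $O(n^2/\rho)$ on a block $B$. We may thus replace $X_R$ by its value at the left end $y_B$ of the block, at a mean cost of $L^{a^2+o(1)}/\rho$. By \eqref{eq:trunc}, \eqref{eq:good} and \eqref{eq:gauss}, passing from the exponential to $\Theta$ costs $L^{a^2+o(1)}/R$. What remains of the mean over $B$ is $e^{zX_R[y_B]}\Delta_B$. As $B$ is not bad, this contributes
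\[
\ll R^{a^2-c_0}\,\E'e^{\alpha X_R[y_B]}\ll L^{a^2}R^{-c_0}.
\]

This proves \eqref{eq:window}. Cover $I$ by such intervals, up to a remainder of length $O(L^{-1/2})$ on which we use the bound by $\mathcal W$. Then apply Lemma \ref{lem:cutoff} to pass from $K$ to $r$. We obtain the proposition with $c_z(r/K)^{z^2/4}$ in place of $\fg(z)r^{z^2/4}$. By \eqref{eq:cz}, and since $r/K\ge L^{1/4}$, these two constants differ by
\[
\ll r^{a^2}\min\big(K^{-1/2}L^{s^2/4},\ L^{-s^2/16}\big)\ll r^{a^2}L^{-c}.
\]
By \eqref{eq:gauss} this is acceptable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
By H\"older's inequality and the second moment of $\zeta$, the event $\cG^c$ contributes $O(L^{-\infty})$ to $\E Z_{\alpha,T}$. The same is trivially true for $\E W_{\alpha,T}$. With $\lambda=L/r$, independence and \eqref{eq:mertens} give
\begin{equation}\label{eq:arith}
\bE e^{\alpha\bX_r(h)}=\fa(\alpha)\lambda^{a^2}\big(1+O(e^{-c\sqrt\lambda})\big).
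\end{equation}
Take $z=\alpha$ and $r=\sqrt L$ in Proposition \ref{prop:split}, and use \eqref{eq:transfer}. This gives
\[
\E Z_{\alpha,T}=\fa(\alpha)\fg(\alpha)L^{a^2}\big(1+O(L^{-c})\big).
\]
By the convexity bound for $\zeta$, the shift by $h$ changes the moment by $O(T^{-1/3})$. So \eqref{eq:KS} holds.

We turn to the level sets. Let $F(x)=e^{-\alpha x}\mathbf 1_{x>0}$ and fix $\epsilon>0$. There are integrable functions $F^-\le F\le F^+$, with compactly supported Fourier transforms $\widehat{F^\pm}(s)=\int F^\pm(x)e^{-isx}dx$, such that $\int(F^+-F^-)\le\epsilon$; see \cite{GV}. Then $W^-\le W_{\alpha,T}(I)\le W^+$, where, with $X=X(\tau+h)$,
\[
W^\pm=\int_Ie^{\alpha(X-an)}F^\pm(X-an)\,dh=\frac1{2\pi}\int\widehat{F^\pm}(s)\,L^{-az}\int_Ie^{zX}\,dh\,ds .
\]
Apply Proposition \ref{prop:split} with $\lambda=L/r\asymp\exp(n^{1/4})$. Up to an error of mean size $O(L^{-a^2}\lambda^{-c})$,
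\[
W^\pm=\frac{r^{a^2}}{2\pi L^{2a^2}}\int\widehat{F^\pm}(s)\,\fg(\alpha+is)\,r^{-s^2/4}\int_Ie^{\alpha X_r}e^{is(X_r-a\log\lambda)}\,dh\,ds .
\]
Formula \eqref{eq:gauss}, with the exponents $\alpha\pm1/\log\lambda$, gives $\E'[e^{\alpha X_r}|X_r-a\log\lambda|]\ll\lambda^{a^2}\log\lambda$. Since $\int|s|\,r^{-s^2/4}ds\ll1/n$, we may drop the last exponential at a mean cost of $O(L^{-a^2}n^{-3/4})$. The remaining integral over $s$, divided by $2\pi$, is $(\widehat{F^\pm}(0)\fg(\alpha)+o(1))/\sqrt{\pi n}$. Moreover $|\widehat{F^\pm}(0)-1/\alpha|\le\epsilon$. We use Proposition \ref{prop:split} once more, with $z=\alpha$, and let $T\to\infty$ and then $\epsilon\to0$. The result is
\begin{equation}\label{eq:WZ}
\E\Big|\alpha\sqrt{\pi n}\,L^{a^2}\,W_{\alpha,T}(I)-L^{-a^2}Z_{\alpha,T}(I)\Big|\longrightarrow0 .
\end{equation}
The left side of \eqref{eq:LD} equals $\E W_{\alpha,T}+O(1/T)$. So \eqref{eq:LD} follows from \eqref{eq:WZ} and \eqref{eq:KS}.
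\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Equation \eqref{eq:main} follows from \eqref{eq:WZ} and Theorem \ref{thm:moments}. It remains to identify the limit. The measure
\[
\mu^\lambda(dh)=\frac{e^{\alpha\bX_r(h)}}{\fa(\alpha)\lambda^{a^2}}\,dh
\]
depends on $r$ and $L$ only through $\lambda=L/r$. By Lemma \ref{lem:cutoff} in the model, $\mu^\lambda(I)$ converges in $L^1$ as $\lambda\to\infty$. By \eqref{eq:arith}, the conditional expectation of the limit given $(\theta_p)_{p\le P}$ is the integral over $I$ of the product in \eqref{eq:chaos}. The limit is therefore $\mu_\alpha(I)$.

Now fix $\lambda$ and take $r=\lfloor L/\lambda\rfloor$. Only finitely many primes enter $X_r$, so the measure $e^{\alpha X_r(\tau+h)}dh/(\fa(\alpha)\lambda^{a^2})$ converges in law to $\mu^\lambda$ as $T\to\infty$. By Proposition \ref{prop:split} and \eqref{eq:KS}, its mass on $I$ differs from $Z_{\alpha,T}(I)/\E Z_{\alpha,T}$ by $O(\lambda^{-c})+o(1)$ in $L^1$. Let $\lambda\to\infty$. We conclude that the masses of any finitely many intervals converge jointly in law to those given by $\mu_\alpha$. Continuous functions are uniform limits of step functions, so the measures converge in law for the weak topology. By \eqref{eq:main}, the same holds for $W_{\alpha,T}(\cdot)/\E W_{\alpha,T}$.
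\end{proof}

\end{document}
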